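\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\cA}{\mathcal A}\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}\newcommand{\cJ}{\mathcal J}
\newcommand{\cO}{\mathcal O}\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}\newcommand{\cZ}{\mathcal Z}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\Fp}{\mathbb F_p}
\DeclareMathOperator{\Map}{Map}\DeclareMathOperator{\Alg}{Alg}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\head}[1]{\bigskip\noindent{\bf #1}\ }
\newcommand{\pf}[1]{\bigskip{\it #1.\/}\ }

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\centerline{\large\bf Recognition of $E_n$ Operads}

\bigskip
I begin by fixing terminology. An operad is a topological operad $\cA$ with
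$\cA(0)=*$. It is {\it reduced\/} if $\cA(1)$ is weakly contractible. Arities may
be finite sets, and composition with $*$ gives forgetful maps $\cA(I)\to\cA(J)$
for $J\subset I$. I write $\tau_\ell\cA$ for the underlying $\ell$-truncated operad
(cf.\ \cite{F}) and $F(X,I)$ for the space of injections $I\to X$. Limits,
colimits, fibers, mapping spaces and tensor products of operads are always derived,
as in Lurie \cite{L}. An object is {\it $c$-connective\/} if its homotopy vanishes
below degree $c$. A tower of groups $\{A_w\}$ is {\it pro-zero\/} if for each $w$
some map $A_{w'}\to A_w$ is zero.

\head{Definition.} An operad is $E_n$ if a chain of aritywise weak equivalences
joins it to the little $n$-cubes operad $\cC_n$. For $n\ge3$, call $\cA$ a
{\it homology $E_n$ operad\/} if
\begin{enumerate}
\item each $\cA(k)$ is simply connected,
\item $\cA(2)$ is weakly equivalent to $S^{n-1}$,
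\item $H_*(\cA(k);\Z)$ is free abelian of total rank $k!$ for each $k$.
\end{enumerate}

\head{Remark.} In \cite{F} equivalences are required to be equivariant homotopy
equivalences. This makes no difference when each $\cA(k)$ is equivariantly
homotopy equivalent to a free $\Sigma_k$-CW complex, as one sees by passing
through a cofibrant operad.

\bigskip
Boardman and Vogt \cite{BV} characterized $E_1$ and $E_\infty$ operads by
contractibility conditions, and Fiedorowicz did the same for $E_2$ operads by
means of braid groups. He pointed out in \cite{F} that no such principle was known
for $3\le n<\infty$. The methods available in this range compare the operad with a
combinatorial model (cf.\ \cite{Be}, \cite{Ba}, \cite{Sc}). The closest result to
an intrinsic characterization is the theorem of Fresse and Willwacher \cite{FW}.
It says that the cohomology Hopf cooperad of $\cC_n$ determines its
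{\it rational\/} homotopy type, given a suitable involution when $4$ divides $n$.
The main result of this paper is an integral characterization. It assumes nothing
about the compositions or the group actions.

\head{Theorem 1 (Recognition principle).} Let $n\ge4$.

\noindent(i) If $n\not\equiv3\pmod4$, then $\cA$ is $E_n$ iff it is a homology
$E_n$ operad. In particular $\cA$ is $E_n$ iff each space $\cA(k)$ is weakly
equivalent to $F(\R^n,k)$.

\noindent(ii) If $n\equiv3\pmod4$, then $\cA$ is a homology $E_n$ operad iff
$\tau_\ell\cA\simeq\tau_\ell\cC_n$ for every $\ell$.

\head{Remark.} My estimates do not reach $n=3$. In (ii), the passage from the
truncations to the whole operad meets a $\lim^1$ obstruction, which I do not
analyze.

\bigskip
The proof runs as follows. Tensoring $\cA$ with little cubes of large dimension
makes it standard in any given range of arities (Theorems 2 and 3). Orthogonal
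calculus supplies a sequence of obstructions to cancelling the extra factor. The
main work is to show that these vanish at each prime (Theorem 4). The $g$-th
obstruction group is built from graphs with $g$ loops, and such a graph cannot carry
a $(\Z/p)^{g+1}$-cover with connected total space. An induction argument in the
style of Dress turns this observation into a vanishing theorem.

I will often construct maps one arity at a time. Let $\Phi_k\cQ$ be the total fiber
of the cube $I\mapsto\cQ(I)$, $I\subset\{1,\dots,k\}$. Let $\cP,\cQ$ be reduced. By
G\"oppl and Weiss \cite{GW}, the extensions to arity $k$ of a map
$\tau_{k-1}\cP\to\tau_{k-1}\cQ$ are the equivariant sections of a fibration over
$\cP(k)$ with fiber $\Phi_k\cQ$, prescribed on the decomposables $\partial\cP(k)$.
For $\cP=\cC_d$ the pair $(\cP(k),\partial\cP(k))$ is the Fulton--MacPherson
manifold with its boundary. It is $\Sigma_k$-free of dimension $d(k-1)-1$. Maps of
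bimodules with one point in arity $0$ have the same description \cite{DFT}. From
now on I also write $E_n$ for $\cC_n$. The {\it degree\/} of a map of operads means
its degree in arity $2$.

\head{Theorem 2.} Let $\cP$ be a homology $E_n$ operad.

\noindent(i) The fiber $X_I$ of $\cP(I\sqcup\{0\})\to\cP(I)$ is equivalent to
$\bigvee_IS^{n-1}$. The summands are the maps $\cP(2)\to X_I$ given by composing at
the inputs. Composing at the output gives their sum.

\noindent(ii) A map of degree $\pm1$ between truncations of homology $E_n$ operads
is an equivalence. If $p$ is prime and $E_n\to\cQ$ is sufficiently highly connected
in arities $\le p$, then every map $\cP\to\cQ$ has degree prime to $p$.

\noindent(iii) $\cP\otimes E_1$ is a homology $E_{n+1}$ operad.

\pf{Proof} Suppose at first only that $\cP$ is reduced, has connected spaces, and
has $\cP(2)\simeq S^{n-1}$. The forgetful maps give classes
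$\omega_{ij}\in H^{n-1}\cP(I)$. There are $|I|!$ ways to partition an ordered set
$I$ into lists $(i_1,\dots,i_s)$, each starting with its least element. To such a
partition attach the product of the classes
$\omega_{i_1i_2}\omega_{i_2i_3}\cdots\omega_{i_{s-1}i_s}$. Attach also the homology
class which is the product of the brackets $[\cdots[[i_1,i_2],i_3],\dots,i_s]$. On
the product of spheres carrying this bracket, $\omega_{i_ai_b}$ is a generator of
the factor numbered $\max(a,b)$. So the pairing of the two families is diagonal
with entries $\pm1$, as in Sinha \cite{Si}. Thus $H^*\cP(I)$ has rank at least
$|I|!$. For a homology $E_n$ operad these monomials form a basis, and hence
\begin{equation}\label{free}
H^*\cP(I)=\bigoplus_{\text{partitions }\pi\text{ of }I}\ \bigotimes_{J\in\pi}
H^{\rm top}\cP(J).
\end{equation}

(i) In arity 3 the basis expresses $\omega_{0i}\omega_{0j}$ in terms of
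$\omega_{0i}\omega_{ij}$ and $\omega_{0j}\omega_{ji}$. So $1$ and the $\omega_{0i}$
generate $H^*\cP(I\sqcup\{0\})$ as a module over $H^*\cP(I)$, and freely so by a
count of ranks. By Eilenberg--Moore they restrict to a basis of $H^*X_I$. The
fibration has a section, so $X_I$ is simply connected. Now evaluate the
$\omega_{0i}$ on the maps in the statement.

(ii) The first assertion follows from the basis. For the second I adapt an argument
of \cite{HKK}. Consider the mod $p$ Borel spectral sequences for
$\Z/p\subset\Sigma_p$ in arity $p$. By (\ref{free}), all rows but the bottom and the
top one are concentrated in column $0$. Since $E_n(p)/(\Z/p)$ is finite
dimensional, its bottom row is killed by its top row in high degrees. If $p$
divided the degree, the map of spectral sequences would be zero on the top row and
the identity on the bottom row. This is impossible.

(iii) By \cite{SY}, the tensor product of reduced operads with $a$-connected and
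$b$-connected spaces is reduced, with $(a+b+2)$-connected spaces. Work in symmetric
sequences of chain complexes, with generator $x$ in arity $1$. Then
$A=C_*(\cP\otimes E_1)$ is the free associative algebra, in augmented
$\cP$-algebras, on the free $\cP$-algebra on $x$. The bar construction of a free
associative algebra is the suspension of its generator \cite[\S5.2.2]{L}. So
${\rm Bar}\,A$ is the free $\cP$-algebra on $\Sigma x$:
\begin{equation}\label{bar}
({\rm Bar}\,A)(k)\simeq C_*\cP(k)[k].
\end{equation}
For $k=2$ this shows that $(\cP\otimes E_1)(2)\simeq S^n$. By induction it shows
that each $H_*A(k)$ is finitely generated. The coproduct of ${\rm Bar}\,A$ is the
map of $\cP$-algebras for which $\Sigma x$ is primitive, so it is induced by the
forgetful maps. By (\ref{free}) the dual algebra is free commutative in cohomology.
Its Tor over any field is given by the Koszul complex and has dimension $k!$ in
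arity $k$. The cobar spectral sequence therefore gives $\dim H_*A(k)\le k!$ over
every field. The lower bound above finishes the proof.

\head{Remark.} Formula (\ref{bar}) is natural and holds for every reduced $\cP$.
So tensoring with $E_v$ preserves degrees, and it preserves homology isomorphisms
in arities $\le\ell$, with any coefficients. If $v\ge2$ and $\cP(2)$ is nonempty,
then $\cP\otimes E_v$ has simply connected spaces. So in that case equivalences in
arities $\le\ell$ are preserved too.

\head{Theorem 3.} Fix $\ell$. For all large $d$, every homology $E_d$ operad $\cP$
admits an equivalence $\tau_\ell E_d\to\tau_\ell\cP$. The number of homotopy classes
of such equivalences is bounded in terms of $\ell$ alone.

\pf{Proof} Identify $\cP(2)$ with $S=S^{d-1}$. By Theorem 2(i), the space $X_I$ of
a composite operation is obtained by gluing those of its factors along copies of
$S$. Indeed both sides are simply connected and the comparison is a homology
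isomorphism. This says that $\cP$ is coherent in Lurie's sense. To\"en's theorem
(\cite{T}, \cite{MR}) then makes $S$ a $\cP$-algebra in cospans of spaces, an
operation acting by
$$\textstyle\coprod_IS\longrightarrow X_I\longleftarrow S.$$
Let $\cQ(I)$ be the component of this cospan in the space of all such cospans. By
Theorem 2(i) the operad $\cQ$ is independent of $\cP$. So $\cP$ and $E_d$ both map
to its reduced part $\bar\cQ$, where $\bar\cQ(I)$ is the fiber of
$\cQ(I)\to\cQ(1)^I$. For $k\ge2$ we have $\Phi_k\bar\cQ=\Phi_k\cQ$.

Up to homotopy, $X_I$ consists of the incoming spheres, joined by arcs to a point
of the outgoing sphere. This gives a fiber sequence of cubes
$$\Omega\cQ(I)\longrightarrow(\Omega X_I)^I\longrightarrow\Map_*(S,X_I).$$
On total fibers it becomes
$\Omega\Phi_k\cQ\to\prod_{i=1}^k\Omega C_i\to\Omega^{d-1}C$. Here $C$ is the total
fiber of $I\mapsto X_I$, and $C_i$ is that of the face $I\ni i$.

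Put $e=(k-1)(d-2)$, and say ``in the range'' for ``in degrees up to $e+d$ minus a
constant''. By Hilton--Milnor and Freudenthal, $\Omega C_i$ and $\Omega^{d-1}C$ are
wedges of $e$-spheres in the range. Their groups $\pi_e$ are the multilinear Lie
words in the spheres $x_j$, with $j\ne i$ in the first case and all $j$ in the
second. The map between them is the Whitehead product $u\mapsto\pm[x_i,u]$. The
right-normed words ending in $x_k$ form a basis, so
$\prod_{i<k}\Omega C_i\to\Omega^{d-1}C$ is an equivalence in the range. Hence so is
$\Omega\Phi_k\cQ\to\Omega C_k$.

Capping the $k$-th sphere maps $C_k$ to the total fiber of the $X_I$ with
$k\notin I$. This total fiber is $\Phi_k\cP$, and the map is an equivalence in the
range, since its fiber is $C$. The resulting map
$\Omega\Phi_k\cQ\to\Omega\Phi_k\cP$ records the position of the cap. Doubling the
$k$-th input of an operation and then forgetting the old copy gives back the
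operation. So this map is left inverse to $\Omega\Phi_k\cP\to\Omega\Phi_k\cQ$, which
is therefore an equivalence in the range.

For large $d$ and $k\le\ell$ the range exceeds $d(k-1)$. So we can lift
$\tau_\ell E_d\to\tau_\ell\bar\cQ$ to $\tau_\ell\cP$ one arity at a time. (Each
lifting problem lies in the right component, because $\bar\cQ(2)$ is connected and
$\partial E_d(k)$ is nonempty for $k\ge3$.) The lift has degree $\pm1$, so it is an
equivalence.

To count equivalences take $\cP=E_d$. In arity 2 there are at most two. In arity
$k\ge3$ the choices are bounded by the groups
$H^s(E_d(k)/\Sigma_k,\partial;\pi_s\Phi_kE_d)$. By Poincar\'e duality these have the
form $H_i(\Sigma_k;(\pi^{\rm st}_{2k-4-i})^{(k-2)!})$ with $0\le i\le2k-4$. They are
finite, of order bounded in terms of $k$.

\bigskip
I now turn to the cancellation problem, and first recall orthogonal calculus
\cite{W1}. Let $\cJ$ be the category of finite dimensional inner product spaces and
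isometric embeddings, and write $v=\dim V$. A functor $\Psi$ on $\cJ$ has polynomial
approximations $T_g\Psi$. They are formed by finite limits and sequential colimits,
and depend only on the values for large $v$. A map which is
$((g+1)v-{\rm const})$-connected induces an equivalence on $T_g$.

If $\Psi$ is pointed, there are functors $\Psi^{(i)}$ with $\Psi^{(0)}=\Psi$ and fiber
sequences
\begin{equation}\label{der}
\Psi^{(i+1)}(V)\to\Psi^{(i)}(V)\to\Omega^i\Psi^{(i)}(V\oplus\R).
\end{equation}
The structure map $\Psi^{(i)}(V)\to\Psi^{(i)}(V\oplus V')$ extends equivariantly over
$S^{iV'}\wedge\Psi^{(i)}(V)$. The resulting $O(i)$-spectrum is the derivative
$\Theta_i\Psi$. For $g\ge1$ the fiber of $T_g\Psi\to T_{g-1}\Psi$ is
$\Omega^\infty(S^{gV}\wedge\Theta_g\Psi)_{hO(g)}$. Put
$$\Delta_g\Psi=(\Theta_g\Psi)_{hO(g)}.$$
This construction preserves finite limits. The same theory applies to functors with
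values in spectra or complexes. Such a functor is polynomial of degree $\le g$ iff
$\Psi^{(g+1)}=0$.

\head{Example.} Let $N\subset\R^m$ be open and simply connected, let $V\ne0$ and
$k\ge2$, and let $x\in F(N\times V,k)$. Write $\Phi_k(W)$ for the total fiber at $x$
of $I\mapsto F(N\times V\times W,I)$. It is also the total fiber at $x_k$ of the
spaces $N\times V\times W-\{x_i\}_{i\in I}$ with $k\notin I$. Over $N$, such a space
is $N$ with a sphere attached at each $x_i$. So $\Phi_k(W)$ is the cross effect of
the identity functor on the spaces $P_{i+}\wedge S^{m+v-1}\wedge S^W$, where $P_i$ is
the space of paths in $N$ between the projections of $x_i$ and $x_k$.

The Goodwillie tower of the identity (cf.\ \cite{AM}) now gives the tower of
$\Phi_k$. We find that $T_w\Phi_k\simeq*$ for $w<k-1$, that $\Phi_k\to T_w\Phi_k$ is
$(w+1)(m+v+\dim W-2)$-connected, and that
\begin{equation}\label{phi}
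\Theta_w\Phi_k\simeq\bigvee O(w)_+\wedge_{\Sigma_{w_1}\times\dots\times\Sigma_{w_{k-1}}}
\Bigl(\partial_w\wedge S^{w(m+v-1)}\wedge\bigl({\textstyle\prod}P_i^{w_i}\bigr)_+\Bigr).
\end{equation}
The wedge runs over $w_i\ge1$ with sum $w$, and $\partial_w$ is a finite wedge of
spheres of dimension $1-w$.

Let $E_n^w$ be the value at $W=0$ of $T_w$ of the functor $W\mapsto E_{\R^n\oplus W}$.
It follows that $\Phi_kE_n^w\simeq*$ for $k>w+1$, so maps into $E_n^w$ depend only on
$(w+1)$-truncations. It also follows that the connectivity of $E_n(k)\to E_n^w(k)$
tends to infinity with $w$.

\bigskip
The pairings of Steiner operads \cite{GM} and the additivity theorem \cite{L} make
$V\mapsto E_V$ a symmetric monoidal functor from inner product spaces and their
isomorphisms to unital operads (cf.\ also \cite{BS}). Write $\Alg_\cP(-)$ for the
right adjoint of $-\otimes\cP$, and consider the colored operads
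$$\cZ^n_{V,W}=\Alg_{E_V}(E_n\otimes E_W\otimes E_V).$$
A functor on $\cJ$ is a family of objects with $O(V)$-action, together with
coherently associative equivariant maps from the value at $V$ to the value at
$V\oplus V'$. So $\cZ^n$ is a functor on $\cJ\times\cJ$. In $V$ we use the units
$\cO\to\Alg_{E_{V'}}(\cO\otimes E_{V'})$, and in $W$ the maps
$\cO\to\cO\otimes E_{W'}$. Forgetting an $E_{V'}$-structure gives natural,
$O(V')$-equivariant maps
$$\rho:\cZ^n_{V\oplus V',W}\longrightarrow\cZ^n_{V,V'\oplus W},$$
which commute with the maps from $\cZ^n_{V,W}$.

Apply $T_w$ in the variable $W$, set $W=0$, and call the result $\cZ^{n,w}_V$. For
$v\ge3$ it is $\Alg_{E_V}(E^w_{n+v})$. Indeed, the spaces of colors and of
operations of $\cZ^n_{V,W}$ have arity towers, whose $k$-th layers are spaces of
sections with fiber $\Phi_k(W)$ over finite pairs of cohomological dimension at most
$kv$. (For the operations this is worked out below.) By the Example, $T_w$ commutes
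with the formation of these spaces. Define
$$P_w(V)=\Map(\cA,\cZ^{n,w}_V),$$
so that $P_w(V)=\Map(\cA\otimes E_V,E^w_{n+v})$ for $v\ge3$. For $\cA=E_n$ this
functor is pointed, and I denote it by $P^n_w$. Put $D^n_{g,w}=\Delta_gP^n_w$.

\head{Theorem 4.} Let $n\ge4$ and $g\ge1$. The spectra $D^n_{g,w}$ are bounded below
and of finite type, and $D^n_{1,1}$ is $1$-connective. Moreover:

\noindent(i) For every prime $p$, the tower $\{H_i(D^n_{g,w};\Fp)\}_w$ is pro-zero if
$i\le g(n-4)+1$.

\noindent(ii) For $i=-1,0$, the tower $\{H_i(D^n_{g,w};\Q)\}_w$ is pro-zero unless
$g=1$ and $n\equiv3-i\pmod4$.

\bigskip
I postpone the proof and first deduce the recognition principle.

\pf{Proof of Theorem 1} In both parts it is clear that the other condition makes
$\cA$ a homology $E_n$ operad. Conversely let $\cA$ be one. By Theorems 2(iii) and
3, for given $w$ and large $V_0$ there is an equivalence
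$\tau_{w+1}(\cA\otimes E_{V_0})\simeq\tau_{w+1}E_{n+v_0}$. Represent it by maps
$\cA\otimes E_{V_0}\leftarrow\cS\to E_{n+v_0}$, where $\cS$ is freely generated by the
truncation. By the Remark after Theorem 2, these remain equivalences in arities
$\le w+1$ after tensoring with $E_V$. After enlarging $V_0$ we obtain equivalences of
functors
\begin{equation}\label{std}
P_{w'}(V_0\oplus-)\simeq P^n_{w'}(V_0\oplus-),\qquad\text{compatible for }w'\le w.
\end{equation}
The components of $T_0P_w=\colim_VP_w(V)$ which come from such equivalences of
truncations form a nonempty set, and it is finite by Theorem 3. So we can choose
$\xi\in\lim_wT_0P_w$ which lies in one of these components for every $w$.

Suppose $\xi$ has been lifted to $\lim_wT_{g-1}P_w(0)$. Let $M_w$ be the fiber of
$T_gP_w\to T_{g-1}P_w$ over the lift. It is polynomial of degree $\le g$, but it has
no base point yet. For large $V_0$, (\ref{std}) identifies $M_w(V_0\oplus-)$ with the
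$g$-th layer of $P^n_w(V_0\oplus-)$. So $M_w(V)$ is $(gv-{\rm const})$-connected.

Let $R_w$ be $T_g$ of the unreduced suspension of $M_w$. It is homogeneous of degree
$g$, so $R_w(0)=\Omega^\infty\Sigma D_w$ for a tower of spectra $D_w$. By the
Blakers--Massey theorem, $M_w$ is the space of paths in $R_w$ between the two poles.
Hence the obstruction to lifting further lies in $\pi_{-1}\lim_wD_w$. By
(\ref{std}), every finite segment of the tower $\{D_w\}$ is equivalent to the
corresponding segment of $\{D^n_{g,w}\}$. So Theorem 4 holds for $\{D_w\}$.

By Theorem 4(i), $\colim_wH^i(D_w;\Fp)=0$ for $i\le0$. The inverse limit of Adams
spectral sequences \cite{CMP} gives $\lim_w(\pi_iD_w\otimes\Z_p)=0$ for $i\le0$ and all
$p$. The groups $\pi_iD_w$ are finitely generated, so $\lim_w\pi_iD_w=0$. If in
addition the tower $\pi_iD_w$ is rationally pro-zero, then its images are eventually
finite, and so it is pro-zero.

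(i) In this case Theorem 4(ii) makes $\pi_0D_w$ pro-zero. The Milnor sequence gives
$\pi_{-1}\lim D_w=0$, so $\xi$ lifts to $\lim_g\lim_wT_gP_w(0)$. Forgetting the
$E_V$-structure maps $P_w(V)$ to $\Map(\cA,E^w_{\R^n\oplus V})$, which is polynomial of
degree $\le w$ in $V$. So there are compatible maps
$$T_wP_w(0)\longrightarrow\Map(\cA,E_n^w).$$
We obtain a map $\cA\to\lim_wE^w_n\simeq E_n$. It is an equivalence by Theorem 2(ii).

(ii) Now $\pi_{-1}D^n_{g,w}$ is pro-zero for every $g$. Starting high enough in the
tower and descending at each of $w$ steps, we can lift the image of $\xi$ to
$T_wP_w(0)$. This gives a map $\cA\to E_n^w$ for each $w$. As $\pi_0D^n_{1,1}=0$, all
these lifts have the same component in $T_1P_1(0)$, so all the maps have the same
degree. By Theorem 2(ii) this degree is $\pm1$. For large $w$ the map $\cA\to E_n^w$
is then highly connected in arities $\le\ell$. So $\tau_\ell E_n\to\tau_\ell E^w_n$
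lifts to an equivalence $\tau_\ell E_n\to\tau_\ell\cA$.

\bigskip
The rest of the paper proves Theorem 4. The structure maps in the variable $V$ are
hard to describe, and the following device makes it unnecessary to describe them.
Let $SO(2)$ rotate $\C$, and let $t\in H^2BSO(2)$ be the Euler class.

\head{Definition.} A functor $\Psi$ from $\cJ$ to chain complexes has {\it weight
$w$\/} if there are natural equivariant maps $\Psi(V\oplus\C)\to\Psi(V)[2w]$ whose
composite with the structure map $\Psi(V)\to\Psi(V\oplus\C)$ is $t^w$.

\bigskip
Consider a pointed functor of $(V,W)$ with maps $\rho$ as above. The chains on its
$w$-th derivative in $W$ form a functor of weight $w$. For replacing $W$ by
$\C\oplus W$ smashes this derivative with $S^{w\C}$, and the comparison map is the
zero section.

\head{Lemma A.} A functor $\Psi$ of weight $w$ is polynomial of degree $\le w$. Over a
field, for all $i$ and $s$,
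$$\dim H_{\ge s}\Psi^{(i)}(V)\le\dim H_{\ge s+2i}\Psi^{(i)}(V\oplus\C).$$

\pf{Proof} Put $A=\Psi^{(i)}(V)$ and $A'=\Psi^{(i)}(V\oplus\C)$. The group acts
trivially on $A$. The structure map is $t^i$ times an equivariant map
$f:A[2i]\to A'$. So $t^i$ divides $t^w\cdot{\rm id}$ in $\pi_*{\rm End}(A)[[t]]$. For
$i=w+1$ this forces $A=0$. In general it shows that $f$ is injective on Tate
homology. So is its restriction to the $(s+2i)$-connective cover, which is an
equivariant summand of $A[2i]$. This restriction factors through the
$(s+2i)$-connective cover of $A'$, whose Tate homology has rank at most
$\dim H_{\ge s+2i}A'$.

\pf{Proof of Theorem 4(ii)} I use the following results of Fresse, Turchin and
Willwacher \cite{FTW}. The rationalization $E_m^\Q$ has automorphisms of every
nonzero degree. The higher homotopy groups of $\Map(E_m,E_m^\Q)$ at the standard map
are the homology of Kontsevich's graph complex. Its one-loop part lies in the
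degrees $m-j$ with $j\ge1$ and $j\equiv2m+1\pmod4$. For $h\ge2$ its $h$-loop part lies
in degrees between $h(m-3)+2$ and $hm$. Take $m=n+v$ with $v$ even and large. Outside
the excluded case these bounds show that $\pi_{gv+i}\Map(E_m,E_m^\Q)=0$.

Now repeat the construction of $P^n_w$ with $E_n^\Q$ in place of $E_n$, as both source
and target, and call the result $P_w^\Q$. Apply the Remark after Theorem 2 to
$E_n\to E_n^\Q\to{\rm Com}$. It shows that $E_n^\Q\otimes E_V\simeq E^\Q_{n+v}$. Hence
$\Delta_gP^\Q_w=D^n_{g,w}\otimes\Q$ and $\lim_wP^\Q_w(V)=\Map(E_m,E_m^\Q)$. An
automorphism of $E_n^\Q$ of degree 2 acts on these functors by conjugation.

The fiber of $P^\Q_w\to P^\Q_{w-1}$ is $\Omega^\infty J_w(V)$, where $J_w$ is
polynomial by Lemma A. The homotopy of $J_w(V)$ is built, for $k\le w+1$, from
homomorphisms from $H_*(E_m(k),\partial)$ to the Whitehead products of length $w$. The
source has eigenvalue $2^j$ in degree $j(m-1)+k-2$. The target has eigenvalue $2^w$
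and degree $w(m-2)+1$. So $J_w$ splits into generalized eigenspaces, and the one for
$2^h$ lies within a bounded distance of degree $hv$. By (\ref{der}) its only possible
nonzero derivative is the $h$-th.

Thus $\Delta_hP_w^\Q$ has only the eigenvalue $2^h$. It follows that
$H_i(D^n_{g,w};\Q)$ is the generalized $2^g$-eigenspace of $\pi_{gv+i}P_w^\Q(V)$. These
are finite dimensional vector spaces with inverse limit zero, so the tower is
pro-zero.

\bigskip
For part (i) we must study the operations of $\cZ^m_{V,W}$. From now on $m\ge4$ and
$v\ge3$, and $C_*$ and $H_*$ have coefficients in $\Fp$.

Consider right modules over $\cO=E_m\otimes E_W\otimes E_V$, and let $B$ be the free
module on one generator of arity 1. The sifted colimits of tensor powers of $B$ form
the free symmetric monoidal category with sifted colimits on an $\cO$-algebra. So the
category of $E_V$-algebras in it is functorial in $(V,W)$ and has maps $\rho$, just as
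$\cZ^m_{V,W}$ does. In this category $B$ is an $E_m$-algebra, and its endomorphism
operad $Z$ is that of the standard color of $\cZ^m_{V,W}$. For $N\subset\R^m$ open, the
factorization homology $\int_NB$ has underlying module
$I\mapsto F(N\times V\times W,I)$.

Let $N$ be simply connected, and let $S$ be a set of $b$ disjoint balls in $N$. Put
$$Z_{V,W}(S,N)=\Map_{E_V}\bigl(B^{\otimes S},{\textstyle\int_N}B\bigr),$$
pointed by the inclusion of the balls. For $b\ge1$ let $\tilde Z_{V,W}(S,N)$ be the
total fiber of these spaces over the subsets of $S$. Let $\Psi_w(S,N)(V)$ be its $w$-th
derivative in $W$. A dropped subscript $W$ means $W=0$.

By adjunction $Z_{V,W}(S,N)$ is a space of $E_V$-bimodule maps out of
$E_V^{\otimes S}=F(S\times V,-)$. Let $M_k\subset F(S\times V,k)$ consist of the
configurations meeting every copy of $V$. The $k$-th layer of the arity tower of
$\tilde Z$ is the space of equivariant sections over $(M_k,\partial M_k)$ with fiber
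$\Phi_k(W)$. Up to homotopy this is a finite free $\Sigma_k$-pair, and the components
of $M_k$ are simply connected.

The homology of the pair is that of the bimodule indecomposables. The left
indecomposables of an augmented $E_V$-algebra are the $v$-fold desuspension of its
reduced $v$-fold bar construction \cite{Fr}. Since this bar construction is monoidal,
the part involving all of $S$ is $\Sigma^{(b-1)v}x^{\otimes S}$, where $x$ is the right
module concentrated in arity 1. Right indecomposables are also monoidal, and they send
$x$ to the operadic bar construction of $E_V$. In arity $r$ this has free homology in
the degrees $r-1+j(v-1)$, $0\le j<r$. So $H_*(M_k,\partial M_k;\Z)$ is free, of rank
independent of $v$, and lies in the degrees
\begin{equation}\label{src}
(h-1)v+k-h,\qquad b\le h\le k.
\end{equation}

Together with the Example this shows that the tower of $\tilde Z$ in $W$ converges. It
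also shows that $\Psi_w(S,N)(V)$ is filtered, for $w\ge1$, by the spectra of
equivariant sections of $\Theta_w\Phi_k$ over $(M_k,\partial M_k)$, with $k\le w+1$.

For a graph $\Gamma$ with vertex set $S$, let $P_\Gamma(N)$ be the space of maps
$\Gamma\to N$ sending the vertices to the centers of the balls. From (\ref{phi}) we get:

\medskip\noindent$(*)$ {\it For $w\ge1$ and fixed $V$, the spectrum $\Psi_w(S,N)(V)$ has
a finite filtration, natural in $(S,N)$, with quotients
$\Sigma^{wm+s}\Sigma^\infty_+P_\Gamma(N)$. Each $\Gamma$ is connected and has $w$ edges.
The graphs and the integers $s$ do not depend on $m$.}

\medskip
Let $\cU$ be the poset of open sets $U\subset\R^m$ consisting of the complement of a
closed ball and finitely many open balls, all with disjoint closures. Put
$N_U=\R^m-\bar U$. An operad under $E_m$ determines a contravariant isotopy invariant
functor on $\cU$ \cite{AT}. For $Z$ I write $Z_V(U)$. It is equivalent to
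$\Map_{E_V}(B^{\otimes b},B)$ if $U$ has $b$ balls.

\head{Theorem 5.} (i) If $|S|=b\ge1$, then $\tilde Z(S,\R^m)^{(i)}(V)$ is
$$\bigl(i(v-1)+(i+b-1)(m-2)+1\bigr)\text{-connective}.$$
The same holds for each stage of the tower in $W$. The derivatives in $V$ of these
stages are of finite type and converge to those of $\tilde Z(S,\R^m)$, with increasing
connectivity.

\noindent(ii) For $S\subset N_U$, tensoring with the identity on $U$ gives a natural
fiber sequence
$$Z_V(S,N_U)\to Z_V(U\sqcup S)\to Z_V(U).$$

\pf{Proof} (i) Take $N=\R^m$. The spectra $S^{-wV}\wedge\Theta_w\Phi_k$ fit together, as
$V$ grows, to a local system on $F(\R^\infty,k)/\Sigma_k$. This is a finite spectrum
$\Theta$ with $\Sigma_k$-action. I claim that $C_*\Theta$ is a perfect complex over every
subgroup $A\subset\Sigma_k$.

Let $A\ne1$, and let $\chi\subset\R^k$ be the orthogonal complement of the
$A$-invariants. Projection gives a nonconstant equivariant map
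$z:\{1,\dots,k\}\to\chi$. The inclusion of cubes
$F(\R^m\oplus V\oplus W,I)\to F(\R^m\oplus V\oplus W\oplus\chi,I)$ is equivariantly
homotopic to $y\mapsto(y,z)$, naturally in $V$ and $W$. The latter map factors through
the cube $I\mapsto\prod_JF(\R^m\oplus V\oplus W,I\cap J)$, where $J$ runs over the fibers
of $z$. This cube is cartesian, since there are at least two fibers. So
$\Theta\to S^{w\chi}\wedge\Theta$ is $A$-equivariantly null, and $\Theta$ is a retract of
$S(w\chi)_+\wedge\Theta$. The unit sphere $S(w\chi)$ has only proper isotropy groups, so
the claim follows by induction on $A$.

Thus $C_*\Theta$ has a finite model by injective $\Fp[\Sigma_k]$-modules, in the range of
degrees of its homology. Combine (\ref{phi}) and (\ref{src}), put $g=w-h+1$, and note
that $k-h\le g$. We find that $H_*\Psi_w(V)$ has rank bounded independently of $v$, and
that it lies in the bands
$$[\,gv+a_g,\ gv+{\rm const}\,],\qquad a_g=w(m-2)+1-g,\qquad0\le g\le w-b+1.$$
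By (\ref{der}), $\Psi_w^{(i)}(V)$ is built from the $\Psi_w(V\oplus\R^s)$ with $s\le i$,
each desuspended at most $si$ times. So its homology also has bounded rank and lies in
bands, and for $g\ge i$ the lower bounds are unchanged.

By Lemma A this rank is eventually constant as $v$ increases in steps of 2. From then
on the bottom degree rises by at least $2i$ at each step. Hence for large $v$ the bands
with $g<i$ contain no homology. Now $\Psi_w$ has finite values and is polynomial by
Lemma A, so its derivatives are bounded below and of finite type. As $p$ is arbitrary,
$\Theta_i\Psi_w$ is $a_i$-connective, and it vanishes unless $w\ge i+b-1$.

Finally, $\Psi_w$ is a finite extension of the functors
$(S^{gV}\wedge\Theta_g\Psi_w)_{hO(g)}$. So for all $v\ge3$, the spectrum $\Psi_w^{(i)}(V)$
is $(iv+a_i)$-connective, and it vanishes unless $w\ge i+b-1$. The layers of the tower
of $\tilde Z$ in $W$ are $\Omega^\infty\Psi_w(V)_{hO(w)}$, and (i) follows.

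(ii) This is an analogue of the isotopy extension theorem of Knudsen and Kupers
\cite{KK}. Let $U_0$ be the union of the balls of $U$, and put $A=\int_{U_0}B$. The fiber
in question is $\Map_{E_V}(B^{\otimes S},\mathfrak Z)$, where $\mathfrak Z$ is the
centralizer of $A\to B$. The underlying object of $\mathfrak Z$ is the object of
$E_V$-$A$-module maps from $A$ to $B$ \cite[\S5.3.1]{L}. As $B^{\otimes S}$ is a point in
arity 0, it suffices to show that $F(N_U\times V,I)$ is the fiber of
$\mathfrak Z(I)\to\mathfrak Z(\emptyset)$ over the unit.

Let $U'\subset V$ run over the analogue of $\cU$ for $V$. Then $A$ is the colimit of the
modules $\int_{U'}A$, which are free on tensor powers of $A$ \cite{Fr}. So this fiber is
$$\lim_{U'}F(\R^m\times V-\bar U_0\times\bar U',\,I).$$
By the Fadell--Neuwirth fibrations we may take $|I|=1$, provided we allow finitely many
further punctures. Removing disjoint handles of indices $q_j\le v$ from an open subset
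of $V$ gives a strongly cocartesian cube of such complements, with
$(m+v-q_j-1)$-connected edges. Since $m\ge3$, the higher Blakers--Massey theorem and the
convergence theorem of \cite{GoW} show that the limit is the value at $U'=V$. This is
what we need.

\bigskip
Now fix $g\ge1$ and put
$$c=(g-1)(m-3),\qquad L(U)=C_*\Delta_gZ(U),\qquad X(O)=\lim_{U\subset O}L(U),$$
where $O\subset\R^m$ is an open neighborhood of infinity. Define $L_w$ and $X_w$ in the
same way from the $w$-th stage of the tower in $W$. In the sense of manifold calculus
\cite{W2}, $X_w$ is polynomial of degree $\le w+1$. By Theorem 5(i), $X=\lim X_w$.

Call a functor on $\cU$ {\it $\lambda$-small\/} if, for each $U$ with $b\ge0$ balls, the
total fiber over the subsets of these balls is $(b(m-2)+\lambda)$-connective. Theorem
5(i) says that $L$ and $L_w$ are $c$-small.

Let $m$ be large, and let $Y\subset\R^m$ be a regular neighborhood of a finite connected
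complex of codimension at least 3. Its exterior is simply connected and $\partial Y$ is
connected. So the exterior is built from a collar at infinity by handles of index
$\le m-2$. The $b$-th layer of manifold calculus then loses at most $b(m-2)$ degrees
\cite{GoW}. Hence:

\medskip\noindent$(**)$ {\it The limit of a $\lambda$-small functor over $U\subset\R^m-Y$
is $\lambda$-connective.}

\medskip
Let $K(Y)$ be the fiber of $X(\R^m)\to X(\R^m-Y)$. Manifold calculus on $Y$ relative to
its boundary \cite[\S\S9,10]{W2} gives approximations $K(Y)\to K^a(Y)$ with $K^0(Y)=0$.
These are covariant in $Y$, because polynomial functors restrict to polynomial
functors. The $j$-th layer consists of compactly supported sections over
$F(Y,j)/\Sigma_j$, and enlarging $Y$ extends them by zero. By Poincar\'e duality and
Theorem 5(ii), this layer is
\begin{equation}\label{layer}
\Bigl(S^{-j\R^m}\wedge\colim_{S\in F(Y,j)}\cE(S,Y)\Bigr)_{h\Sigma_j},\qquad
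\cE(S,Y)=\lim_{U\subset\R^m-Y}C_*\Delta_g\tilde Z(S,N_U).
\end{equation}

Suppose now that $Y$ is homotopy equivalent to a torus. Choose a cofinal sequence of
finite $p$-group quotients of $\pi_1Y$, and let $Y_s$ be their classifying spaces. Then
\begin{equation}\label{paths}
\lim_{U\subset\R^m-Y}C_*P_\Gamma(N_U)\simeq\lim_sC_*P_\Gamma(Y_s),
\end{equation}
and the right side is concentrated in degree 0. To see this, note that
$\colim_UC^*N_U\simeq C^*Y$ by Alexander duality, and that $\colim_sC^*Y_s\simeq C^*Y$.
Both colimits commute with tensor products, the first because $U$ runs over a sifted
category once isotopy equivalences are inverted \cite{AF}. The Eilenberg--Moore theorem
applies to $N_U$ and to $Y_s$ \cite{Dw}. So both sides of (\ref{paths}) are dual to a
tensor product of copies of $\Fp\otimes_{C^*Y}\Fp$, one for each edge of $\Gamma$.

Put $\hat\Psi_w(S,Y)=\lim_UC_*\Psi_w(S,N_U)$. Below, $\kappa$ denotes constants which
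depend only on $g$ and $j$.

\head{Lemma B.} Let $Y$ be a homotopy torus, $|S|=j\ge1$, and $u=g+j-1$. For large $m$
there is a natural map
$$\cE(S,Y)\longrightarrow\bigl(\Theta_g\hat\Psi_u(S,Y)\bigr)_{h(O(g)\times O(u))}$$
with $((u+1)m-\kappa)$-connective fiber. Moreover
$\Theta_g\hat\Psi_u\simeq\hat\Psi_u^{(g)}(\R^3)[-3g]$.

\pf{Proof} Consider the fiber of the map from $\tilde Z(S,N_U)$ to the $u$-th stage of
its tower in $W$. For $U$ with $b$ balls, let $R$ be the total fiber of these fibers
over the subsets of the balls. Put $\lambda=(u+1+b)(m-2)$.

The homology of $\Omega N_U$ is a tensor algebra with one generator of degree $m-2$ for
each ball, so $\Sigma^\infty_+P_\Gamma(N_U)$ is $0$-small. By (\ref{phi}) and (\ref{src}),
$\Psi_w(S,N_U)(V)$ is then $w(m-2)$-small. Hence $R(V)$ is $\lambda$-connective for all
$V$, and $R^{(i)}(V)$ is $(\lambda-\kappa)$-connective for $i\le u+1$.

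By Lemma A the $u$-th stage is polynomial of degree $\le u$ in $V$. So Theorem 5(ii)
identifies $R^{(u+1)}$ with $\tilde Z(S',\R^m)^{(u+1)}$, where $|S'|=j+b$. By Theorem
5(i), the assertion
$$R^{(i)}(V)\text{ is }(iv+\lambda-\kappa)\text{-connective}$$
holds for $i=u+1$. For smaller $i$ it holds when $v=3$. The sequence (\ref{der}) then
gives it in general, by descending induction on $i$ and ascending induction on $v$.
Take $i=g$ and apply $(**)$. We conclude that replacing $\tilde Z$ by its $u$-th stage
changes $\cE(S,Y)$ only by a $((u+1)m-\kappa)$-connective term.

It remains to treat the layers $w\le u$. The layer $w=0$ is constant in $V$. The others
are polynomial, so their derivatives are obtained from finitely many values by finite
limits and homotopy orbits. On small functors these operations commute with the limit
over $U$, as one sees from $(**)$ by approximating homotopy orbits by skeleta. So the
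$w$-th layer contributes $(\Theta_g\hat\Psi_w)_{h(O(g)\times O(w))}$.

The functor $\hat\Psi_w$ has weight $w$. By (\ref{phi}), (\ref{src}) and (\ref{paths}),
its homology lies in degrees $\le(w-j+1)v+{\rm const}$. By (\ref{der}) the same is true
of each $\hat\Psi_w^{(i)}$. But if $\hat\Psi_w^{(i)}\ne0$, Lemma A shows that its top
degree grows at least like $iv$. So $\hat\Psi_w$ is polynomial of degree $\le w-j+1$.
Thus the layers $w<u$ contribute nothing, and $\hat\Psi_u$ has degree $\le g$. The last
assertion now follows from (\ref{der}).

\head{Lemma C.} Let $G=(\Z/p)^r$ with $r\ge1$. For every $q$ there is a finite
$G$-complex $Q$ such that $Q^G=\emptyset$, the space $Q^H$ is $q$-connected for every
proper subgroup $H$, and $H_r(Q/G)\ne0$.

\pf{Proof} Take the unit sphere in a large multiple of the reduced regular
representation. Its orbit space approximates that of the infinite multiple. Let
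$\tilde Q_G$ be the unreduced suspension of this infinite sphere. Its $G$-fixed set is
$S^0$ and its other fixed sets are contractible. We must show that
$H_{r+1}(\tilde Q_G/G)\ne0$. For $r=1$ this orbit space is the suspension of $B\Z/p$.

For $r>1$ choose $C\subset G$ of order $p$, and let $C\subset H$. The $H/C$-fixed set of
$\tilde Q_G/C$ is the union, along $\tilde Q_G^H$, of the spaces $\tilde Q_G^{H'}/C$, where
$H'$ runs over the complements of $C$ in $H$. It is contractible if $H\ne G$. If $H=G$ it
is the unreduced suspension $\Sigma$ of $p^{r-1}$ disjoint copies of $BC$. Hence
$\tilde Q_G/C\simeq\tilde Q_{G/C}\wedge\Sigma$ as a $G/C$-space. Since $H_1\Sigma\ne0$,
the result follows by induction.

\pf{Proof of Theorem 4, concluded} I first relate $X_w$ to $D^m_{g,w}$. For a reduced
operad $\cQ$ under $E_m$ there is a natural equivalence (\cite{DT}, \cite{AT})
$$\Omega^{m+1}\Map(E_m,\cQ)\simeq\lim_{U\in\cU}\cQ(U).$$
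Let $Z^w$ be the $w$-th stage of $Z$, and take for $\cQ$ its reduced part. The left side
is the fiber of the map $\Omega^{m+1}P^m_w\to\Omega^mZ^w(1)$ which records the color. The
right side is the fiber of a map $\lim_UZ^w(U)\to\Omega^mZ^w(1)$. This limit is finite,
as $Z^w$ is polynomial in $U$. By Theorem 5(i), $\Delta_g\Omega^mZ^w(1)$ is
$(c-2)$-connective. So $D^m_{g,w}$ is bounded below and of finite type, and
\begin{equation}\label{deloop}
H_iX_w(\R^m)\cong H_{i+m+1}D^m_{g,w}\qquad(i<c-3).
\end{equation}
For $g=w=1$ the layers of $X_1(\R^m)$ have $b\le2$, so they are $(-4)$-connective. Hence
$D^m_{1,1}$ is $(m-3)$-connective, and in particular $1$-connective.

It now suffices to prove the following claim.

\medskip\noindent{\it Given $p$, $g$ and $w$, for all large $m$ the map
$H_iX(\R^m)\to H_iX_w(\R^m)$ is zero for $i<c-g-2$.}

\medskip
Indeed, $H_iX(\R^m)$ is the limit of the finite groups $H_iX_{w'}(\R^m)$, so one of these
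already maps to zero. By (\ref{deloop}), for each $i\le g(m-4)+1$ some map
$H_iD^m_{g,w'}\to H_iD^m_{g,w}$ is zero. Take $m-n$ even. Since
$P^m_w=P^n_w(\R^{m-n}\oplus-)$, the Thom isomorphism identifies the towers $H_*D^m_{g,w}$
and $H_{*-g(m-n)}D^n_{g,w}$. This gives (i).

To prove the claim put $a=w+1$ and $G=(\Z/p)^{g+1}$. Let $G$ act freely on the torus
$T=(S^1)^{g+1}$. Choose $q$ large in terms of $g$ and $a$, and take $Q$ as in Lemma C.
Triangulate it so that $Q/G$ is a simplicial complex. For a simplex $\sigma$ of $Q/G$ let
$G_\sigma$ be its isotropy group. The preimage of its dual cone in $(Q\times T)/G$ is
homotopy equivalent to $T/G_\sigma$. All these preimages lie in
$({\rm Cone}(Q)\times T)/G\simeq T/G$.

Now let $m$ be large, and embed this last complex in $\R^m$. Nested regular
neighborhoods give a diagram
$$Y_\sigma\subset Y\subset Y_0,\qquad Y_\sigma\simeq T/G_\sigma,\qquad Y\simeq T/G,$$
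where $Y_0$ is a ball. The poset of the $\sigma$ has classifying space $Q/G$. I assert
that
\begin{equation}\label{dress}
\colim_\sigma K^a(Y_\sigma)\to K^a(Y)\quad\text{has $c$-connective cofiber.}
\end{equation}

We check this on the layers (\ref{layer}) with $j\le a$. The error term of Lemma B
contributes only in degrees $\ge(u+1-j)m-\kappa=gm-\kappa$, which exceeds $c$. For the
main term we may ignore homotopy orbits, since they preserve colimits and connectivity.
By Lemma B and $(*)$, what remains is built from shifts by $um+s$, with $|s|\le\kappa$,
of the complexes (\ref{paths}). Here $\Gamma$ is connected, with $j$ vertices and $u$
edges. So $\pi_1\Gamma$ is free of rank $g$.

The inclusion $F(Y,j)\subset Y^j$ is $(m-1)$-connected, and likewise for $Y_\sigma$. So in
the range that matters, the colimit over $S$ turns (\ref{paths}) into
$\lim_sC_*\Map(\Gamma,Y_s)$. Put $\pi=\pi_1Y$, so that $\pi/p\pi=G$. We may take
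$Y_s=B(\pi/p^s\pi)$ and $Y_{\sigma,s}=B(\pi_1Y_\sigma/p^s\pi)$. Then $Y_{\sigma,s}\to Y_s$
is a covering with fiber $G/G_\sigma$. The fiber of
$$\colim_\sigma\Map(\Gamma,Y_{\sigma,s})\longrightarrow\Map(\Gamma,Y_s)$$
over a map with holonomy group $H\subset G$ is therefore
$\colim_\sigma(G/G_\sigma)^H\simeq Q^H$. But $H$ is generated by $g$ elements, so it is a
proper subgroup, and $Q^H$ is $q$-connected. The main term of the cofiber is thus
$((g-1)m+q-\kappa)$-connective. This proves (\ref{dress}).

Finally let $x\in H_iX(\R^m)$ with $i<c-g-2$, and choose $0\ne z\in H_{g+1}(Q/G)$. By
$(**)$, the maps from $K(Y_\sigma)$ and from $K(Y)$ to $K(Y_0)=X(\R^m)$ have $c$-connective
cofibers. So
$$z\otimes x\in H_{i+g+1}\bigl(C_*(Q/G)\otimes X(\R^m)\bigr)$$
lifts to a class $y$ in the homology of $\colim_\sigma K(Y_\sigma)$. As $z$ has positive
degree, $y$ maps to zero in $X(\R^m)$. As $i+g+2<c$, it already maps to zero in $K(Y)$,
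and hence in $K^a(Y)$. By (\ref{dress}) it maps to zero in $\colim_\sigma K^a(Y_\sigma)$.

Therefore $z\otimes x$ vanishes in the homology of $C_*(Q/G)\otimes K^a(Y_0)$, and so $x$
vanishes in that of $K^a(Y_0)$. Since $X_w$ is polynomial of degree $\le a$, the map
$X(\R^m)\to X_w(\R^m)$ factors through $K^a(Y_0)$. This proves the claim, and with it
Theorems 4 and 1.

\head{Remark.} The rational analogue of Theorem 4(i) fails for $g=1$, because the
one-loop classes of \cite{FTW} occur in arbitrarily negative degrees. So the use of
finite covering groups cannot be replaced by a characteristic-free argument. It costs
$g+1$ degrees, and this loss is what excludes $n=3$.

\begin{thebibliography}{FTW}
\bibitem[AF]{AF} D. Ayala and J. Francis, Factorization homology of topological
manifolds, J. Topol. 8 (2015).
\bibitem[AM]{AM} G. Arone and M. Mahowald, The Goodwillie tower of the identity functor
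and the unstable periodic homotopy of spheres, Invent. Math. 135 (1999).
\bibitem[AT]{AT} G. Arone and V. Turchin, On the rational homology of high-dimensional
analogues of spaces of long knots, Geom. Topol. 18 (2014).
\bibitem[Ba]{Ba} M. Batanin, Locally constant $n$-operads as higher braided operads,
J. Noncommut. Geom. 4 (2010).
\bibitem[Be]{Be} C. Berger, Combinatorial models for real configuration spaces and
$E_n$-operads, Contemp. Math. 202 (1997).
\bibitem[BS]{BS} S. Barkan and J. Steinebrunner, Segalification and the Boardman--Vogt
tensor product, preprint (2023).
\bibitem[BV]{BV} J. M. Boardman and R. M. Vogt, Homotopy invariant algebraic structures
on topological spaces, Lecture Notes in Math. 347 (1973).
\bibitem[CMP]{CMP} J. Caruso, J. P. May and S. Priddy, The Segal conjecture for
elementary abelian $p$-groups II, Topology 26 (1987).
\bibitem[DFT]{DFT} J. Ducoulombier, B. Fresse and V. Turchin, Projective and Reedy model
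category structures for (infinitesimal) bimodules over an operad, Appl. Categ.
Structures 30 (2022).
\bibitem[DT]{DT} J. Ducoulombier and V. Turchin, Delooping the functor calculus tower,
Proc. London Math. Soc. 124 (2022).
\bibitem[Dw]{Dw} W. Dwyer, Strong convergence of the Eilenberg--Moore spectral sequence,
Topology 13 (1974).
\bibitem[F]{F} Z. Fiedorowicz, Constructions of $E_n$ operads, arXiv:math/9808089.
\bibitem[Fr]{Fr} J. Francis, The tangent complex and Hochschild cohomology of
$E_n$-rings, Compos. Math. 149 (2013).
\bibitem[FTW]{FTW} B. Fresse, V. Turchin and T. Willwacher, The rational homotopy of
mapping spaces of $E_n$ operads, arXiv:1703.06123.
\bibitem[FW]{FW} B. Fresse and T. Willwacher, The intrinsic formality of $E_n$-operads,
J. Eur. Math. Soc. 22 (2020).
\bibitem[GM]{GM} B. Guillou and J. P. May, Equivariant iterated loop space theory and
permutative $G$-categories, Algebr. Geom. Topol. 17 (2017).
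\bibitem[GoW]{GoW} T. Goodwillie and M. Weiss, Embeddings from the point of view of
immersion theory II, Geom. Topol. 3 (1999).
\bibitem[GW]{GW} F. G\"oppl and M. Weiss, A spectral sequence for spaces of maps between
operads, arXiv:1810.05589.
\bibitem[HKK]{HKK} G. Horel, M. Krannich and A. Kupers, Two remarks on spaces of maps
between operads of little cubes, arXiv:2211.00908.
\bibitem[KK]{KK} B. Knudsen and A. Kupers, Embedding calculus and smooth structures,
Geom. Topol. 28 (2024).
\bibitem[L]{L} J. Lurie, Higher Algebra (2017).
\bibitem[MR]{MR} E. Mann and M. Robalo, Brane actions, categorifications of
Gromov--Witten theory and quantum K-theory, Geom. Topol. 22 (2018).
\bibitem[Sc]{Sc} C. Schlichtkrull, Combinatorial and homotopical aspects of
$E_n$-operads, Doc. Math. (2026).
\bibitem[Si]{Si} D. Sinha, The (non-equivariant) homology of the little disks operad,
in OPERADS 2009, S\'emin. Congr. 26 (2013).
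\bibitem[SY]{SY} T. Schlank and L. Yanovski, The $\infty$-categorical Eckmann--Hilton
argument, Algebr. Geom. Topol. 19 (2019).
\bibitem[T]{T} B. To\"en, Operations on derived moduli spaces of branes, arXiv:1307.0405.
\bibitem[W1]{W1} M. Weiss, Orthogonal calculus, Trans. Amer. Math. Soc. 347 (1995);
erratum, 350 (1998).
\bibitem[W2]{W2} M. Weiss, Embeddings from the point of view of immersion theory I,
Geom. Topol. 3 (1999).
\end{thebibliography}
\end{document}
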